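\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Bounds for nonorientable surfaces in $M\times I$]{Three-dimensional bounds for nonorientable surfaces in $M\times I$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed orientable $3$-manifold and let $F$ be a closed connected surface, orientable or not, smoothly embedded in $M\times I$. We show that the $\Z_2$-Thurston norm of the homology class of $F$ is at most three times the genus of $F$. This is a nonorientable version, up to a universal constant, of a theorem of Gabai. It gives arbitrarily large genus bounds in examples where both singular surfaces and homology cobordism invariants give bounded ones.
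\end{abstract}

\maketitle

\section{Statement of results}

\subsection{Introduction}

Throughout, $M$ is a closed connected orientable $3$-manifold, and surfaces in $M\times I$ are smooth and lie in the interior. The \emph{genus} of a closed surface $F$ is $h(F)=\dim H_1(F;\Z_2)$, so an orientable handle counts twice. For a compact surface $S$ with components $S_i$ we put
\[ \chi_-(S)=\sum_i\max(0,-\chi(S_i)). \]
The \emph{$\Z_2$-Thurston norm} $\|a\|$ of a class $a\in H_2(M;\Z_2)$ is the least value of $\chi_-$ on closed surfaces embedded in $M$ that represent $a$ \cite{JRT}.

How much simpler can a surface become when it is given a fourth dimension? For oriented surfaces and integral classes, Gabai \cite{G} showed that not even a singular surface in $M$ can beat the Thurston norm, so projecting to $M$ answers the question. Modulo $2$ this argument breaks down. The nonzero class of the lens space $L(2k,1)$ is represented by a map of $\RP^2$, while Bredon and Wood \cite{BW} showed that the least genus of an embedded representative is $k$. (For recent work on singular representatives see \cite{DZ}.)

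The four-dimensional problem was taken up by Levine, Ruberman and Strle \cite{LRS}, who solved it for lens spaces.

\begin{theorem}[\cite{LRS}]\label{lens}
Let $N$ be the least genus of a nonorientable surface embedded in $L(2k,q)$. A connected surface of genus $h$ and normal Euler number $e$, embedded in $L(2k,q)\times I$ and nonzero in mod $2$ homology, satisfies
\[ N\leq h-|e|/2. \]
\end{theorem}

Their proof gives a lower bound for $h$ in terms of Heegaard Floer correction terms; see also \cite{NW}. That bound requires $M$ to be a rational homology sphere, and it sees only the homology cobordism class of $M$. For general $M$ it has remained open, as far as we know, whether a bound on the genus in $M\times I$ implies any bound on the norm in $M$. We prove that it does.

Our approach comes from Lobb's bounds for Rasmussen's invariant \cite{Lo}. Lobb does not compute homology. He takes a class known in advance to be nonzero, projects it to a single vertex of the cube of resolutions, and bounds its degree by counting circles there. The mirror diagram supplies the opposite inequality. We do the same one dimension higher. To a diagram of $F$ we attach a sum, indexed by ways of resolving the diagram, which is known in advance to be nonzero. Each summand belongs to a surface embedded in $M$, and a degree count bounds the complexity of that surface whenever the summand is nonzero.

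Lee's classes, which Lobb uses, depend on an orientation. We replace them by the total homology of the $\mathfrak{sl}_2$ matrix factorization complex of Khovanov and Rozansky \cite{KR1,KR2}, which underlies Rasmussen's $E(-1)$ spectral sequence \cite{R}. It was Ballinger \cite{Ba} who discovered that a nonorientable band induces an isomorphism on this homology, and he used it to bound nonorientable slice genera. Reading local maps as embedded surfaces goes back to Bar-Natan \cite{BN}, and in $3$-manifolds to Asaeda and Frohman \cite{AF}. What is new here is a way to attach surfaces to the chain homotopies as well, with control on their complexity.

\subsection{Results}

We identify $H_2(M\times I;\Z_2)$ with $H_2(M;\Z_2)$.

\begin{theorem}\label{main}
Every closed connected surface $F$ embedded in $M\times I$ satisfies
\[ \|[F]\|\leq 3h(F). \]
\end{theorem}

This compares the two minimal genus functions. Write $h_3(a)$ and $h_4(a)$ for the least genus of a connected embedded surface representing $a$ in $M$ and in $M\times I$ respectively.

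\begin{prop}\label{compare}
For every $M$ and every $a\in H_2(M;\Z_2)$,
\[ h_4(a)\leq h_3(a)\leq 3h_4(a)+2\dim H_2(M;\Z_2). \]
\end{prop}

The next examples are out of reach of both of the earlier methods.

\begin{prop}\label{example}
For $k\geq 2$, let $J_k$ be the $(2k,2k+1)$ torus knot and let $M_k$ be $+2$ surgery on $J_k\#{-J_k}$. The nonzero class $a\in H_2(M_k;\Z_2)$ is represented by a map of a surface of genus $3$. It is also represented by an embedded $\RP^2$ in a homology cobordism from $M_k$ to itself. Nevertheless
\[ h_4(a)\geq (k-2)/3. \]
\end{prop}

Theorem \ref{main} is a weakening of a result which takes the normal bundle into account.

\begin{definition}
Orient $M\times I$. The normal Euler number $e(F)\in\Z$ is the signed count of zeros of a generic section of the normal bundle of $F$. The sign of a zero does not depend on the choice of a local orientation of $F$.
\end{definition}

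\begin{theorem}\label{euler}
Every closed connected surface $F$ embedded in $M\times I$ satisfies
\[ \|[F]\|\leq 3\bigl(h(F)-|e(F)|/2\bigr). \]
\end{theorem}

Rearranging, we obtain an extension to every $M\times I$ of the Whitney--Massey inequality $|e|\leq 2h$ for surfaces in $S^4$ \cite{Ma}.

\begin{corollary}
$|e(F)|\leq 2h(F)-\frac23\|[F]\|$.
\end{corollary}

\begin{remark}
We do not determine the best possible constant in Theorems \ref{main} and \ref{euler}, so we estimate $h_4$ but do not compute it. For lens spaces Theorem \ref{lens} is stronger.
\end{remark}

\begin{proof}[Proof of Proposition \ref{compare}]
The first inequality is clear, and so is the second when $a=0$. Otherwise Theorem \ref{main} gives a representative $S\subset M$ with $\chi_-(S)\leq 3h_4(a)$. Discard null-homologous unions of components until the classes of the remaining components are linearly independent. At most $\dim H_2(M;\Z_2)$ components remain, and each has genus at most $\chi_-+2$. Joining them by tubes adds their genera.
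\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
The knot $J_k\#{-J_k}$ is slice, so $M_k$ is homology cobordant to $\RP^3$. The double of this cobordism along $\RP^3$ contains the required $\RP^2$.

The manifold $M_k$ is the union of the exteriors $E$ and $E'$ of $J_k$ and $-J_k$, glued so that the meridians agree and the longitudes agree modulo $2$. Also $E$ is the union of solid tori $U$ and $U'$ along an annulus, whose core $f$ runs $2k$ times around $U$ and $2k+1$ times around $U'$. Pushed to $\partial E$, the curve $f$ is congruent modulo $2$ to the longitude. It is a square in $\pi_1(U)$, so it bounds a singular M\"obius band in $E$. The same holds in $E'$. The two boundary curves differ by a square in $\pi_1(\partial E)$, so they cobound a singular twice-punctured $\RP^2$ in $\partial E$. The resulting surface has genus $3$. It represents $a$ because its Mayer--Vietoris boundary is $[f]\neq0$.

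By Theorem \ref{main} it remains to show that $\|a\|\geq k-2$. The frontiers of $U$, $U'$ and $E'$ consist of three annuli joined along two copies of $f$. Among representatives $S$ of $a$ with $\chi_-(S)=\|a\|$, choose one minimizing, in order, the number of points on these two circles, the number of closed curves in the annuli, and the number of components. Compression does not increase $\chi_-$. So the innermost disc and outermost arc arguments show that $S$ meets each annulus in $m$ spanning arcs, or in essential circles if $m=0$. The number $m$ is even, since $f$ is null-homologous modulo $2$.

The surfaces $S\cap U$, $S\cap U'$ and $S\cap E'$ have no closed components and have essential boundary curves. They therefore contain at most $m/2k$, at most $m/(2k+1)$, and no discs respectively. Their Euler characteristics add up to $\chi(S)+m$, so
\[ -\chi(S)\geq m-\frac{m}{2k}-\frac{m}{2k+1}+\chi_-(S\cap U)\geq \frac m2+\chi_-(S\cap U). \]
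Attach $m/2$ bands to $S\cap U$ along arcs of $f$, making its boundary disjoint from $f$. Then cap off with discs in a solid torus with meridian $f$. This gives a closed surface in $L(2k,1)$, and raises $\chi_-$ by at most $m/2$. The core of $U$ generates $H_1(M_k)$, so this surface meets it an odd number of times. By \cite{BW} it has $\chi_-\geq k-2$. Hence $\chi_-(S)\geq-\chi(S)\geq k-2$.
\end{proof}

\section{Proof of main results}

We work over the field $\F$ with two elements, so there are no signs and $[f,g]=fg+gf$. The only fact we need about Khovanov homology \cite{Kh} is that for an unlink it is concentrated in homological degree $0$. Lemmas \ref{structure} and \ref{band} are versions of results in \cite{KR1,KR2,Ba}. We prove them because we need the maps in a particular form.

Let $X$ be a finite set of variables of degree $2$. A \emph{factorization} over $X$ is a graded free $\F[X]$-module with a linear endomorphism $d$ of degree $3$ such that $d^2=\sum_{x\in X}x^3$. For two factorizations, $\Hom$ denotes the span of the homogeneous $\F[X]$-linear maps, which is a complex under $f\mapsto[d,f]$. The shift $\{n\}$ raises degrees by $n$.

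For a linear form $\alpha$ and a quadratic form $\beta$, let $(\alpha,\beta)$ be the free module on generators $1$ and $\theta$, of degrees $0$ and $-1$, with $d\theta=\alpha\cdot 1$ and $d1=\beta\theta$. Changes of basis show that $(\alpha,\beta)\otimes(\alpha',\beta')$ is isomorphic to
\[ (\alpha+\alpha',\beta)\otimes(\alpha',\beta+\beta')\qquad\text{and to}\qquad(\alpha,\beta+\gamma\alpha')\otimes(\alpha',\beta'+\gamma\alpha) \]
for any linear form $\gamma$. It follows that:
\begin{itemize}
\item[$(*)$] if $\alpha$ and $\alpha'$ are independent, then $(\alpha,\beta)\otimes(\alpha',\beta')$ is determined up to isomorphism by the span of $\alpha,\alpha'$ and by $\alpha\beta+\alpha'\beta'$.
\end{itemize}

Put $K(x,y)=(x+y,\,x^2+xy+y^2)$. The three pairings of four cyclically ordered points $x_1,\dots,x_4$ give
\begin{gather*}
P_0=K(x_1,x_2)\otimes K(x_3,x_4),\qquad P_1=K(x_2,x_3)\otimes K(x_1,x_4),\\
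P_\times=K(x_1,x_3)\otimes K(x_2,x_4).
\end{gather*}
Let $y=x_1+x_2+x_3$, $p=x_1+x_2$, $q=x_2+x_3$ and $r=p+q$. Then $y,x_4,p,q$ are linear coordinates, and $x_1^3+x_2^3+x_3^3=y^3+pqr$. Using $(*)$ we fix identifications $P_\bullet=K(y,x_4)\otimes Q_\bullet$, where
\[ Q_0=(p,qr),\qquad Q_1=(q,pr),\qquad Q_\times=(r,pq). \]
Define $\sigma,\eta:Q_0\to Q_1$, and hence $\sigma,\eta:P_0\to P_1$, by
\[ \sigma(1)=r\theta,\quad\sigma(\theta)=1,\qquad\eta(1)=1,\quad\eta(\theta)=\theta. \]
They have degrees $1$ and $0$, and they satisfy $[d,\sigma]=0$ and $[d,\eta]=r\sigma$.

\begin{definition}
Let $D$ be an unoriented tangle diagram on a compact oriented surface. Mark points on $D$, including the endpoints, which cut it into arcs and single crossings with distinct ends. Give each mark a variable. To an arc we assign $K(x,y)$. To a crossing we assign $P_0\{-1\}\oplus P_1\{1\}$ with differential $d+\sigma$, where $P_0$ and $P_1$ correspond to its $0$- and $1$-resolutions. We write $C(D)$ for the tensor product of these pieces over their shared variables, regarded as a factorization over the endpoints of $D$.
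\end{definition}

A \emph{state} $v$ is a choice of resolution at each crossing. Let $\kappa(v)$ be half the number of $1$-resolutions minus half the number of $0$-resolutions. Then
\[ C(D)=\bigoplus_v C(D_v)\{2\kappa(v)\},\qquad d=d_0+d_1, \]
where $d_0$ preserves the state and $d_1$ is the sum of the maps $\sigma$. Note that $d_1^2=0$ and $[d_0,d_1]=0$.

Let $A=\F[x]/(x^2)$, with $1$ in degree $-1$, with $x$ in degree $1$, and with zero differential. Let $\overline C(D)$ be the tensor product of $K(x,y)$ for each strand of $D$ with ends $x,y$ and of $A$ for each closed component.

\begin{lemma}\label{structure}
\begin{enumerate}
\item There is a homotopy equivalence $C(D)\simeq\overline C(D)$ of degree $0$.
\item If $D$ and $D'$ have the same $2m$ endpoints and together form $\ell$ closed curves, then $\Hom(C(D),C(D'))$ has homology $A^{\otimes\ell}\{m\}$. The variable of a mark acts as $x$ on the factor belonging to its curve.
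\item Suppose that replacing $P_0$ by $P_1$ somewhere in $D$ or $D'$ changes $\ell$. Then composition with $\sigma$ induces the multiplication of $A$, or the comultiplication
\[ 1\mapsto 1\otimes x+x\otimes1,\qquad x\mapsto x\otimes x, \]
on the factors concerned.
\end{enumerate}
\end{lemma}

Taking $D$ empty, parts (2) and (3) describe the homology of a closed diagram.

\begin{proof}
In the factorization of a crossing, $\theta\in Q_0$ and its differential span a contractible part. The quotient is generated by $1\in Q_0$ in degree $-1$ and $\theta\in Q_1$ in degree $0$, with $d1=r\theta$ and $d\theta=pq\cdot1$. This is $Q_\times$, so a crossing is equivalent to $P_\times$. Next, $(*)$ gives
\[ K(x,y)\otimes K(y,z)\cong(x+y,0)\otimes K(x,z), \]
which is equivalent to $K(x,z)$ over $\F[x,z]$. So marks may be erased one at a time. A closed component ends as $K(x,x)=(0,x^2)$, whose homology is $A$. This proves (1).

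Part (2) follows, because the dual of $K(x,y)$ is $K(x,y)\{1\}$, the module $A$ is self-dual, and the map $1\mapsto\theta$, $\theta\mapsto0$ is a null-homotopy of $x+y$ on $K(x,y)$.

In (3), suppose the two numbers of curves are $\ell$ and $\ell+1$. The cone of $\sigma$ is obtained by putting a crossing at the site, and this gives $\ell$ curves. Comparing dimensions, $\sigma$ induces a map of rank $2^\ell$. This map has degree $1$, is linear over all the variables, and is defined on a cyclic module. For a merge, the generator can only go to the generator. For a split, it must go to the generator times a nonzero linear form which is annihilated by $x'+x''$, where $x'$ and $x''$ belong to the two new curves. The only such form is $x'+x''$.
\end{proof}

Consider a single arc or crossing, and a strand of it with ends $x,x'$. By Lemma \ref{structure}(1) we may choose an endomorphism $\zeta$ of its factorization, of degree $-1$, with $[d,\zeta]=x+x'$.

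Now let $D_0$ and $D_1$ be knot diagrams which differ only in a disc, where they are $P_0$ and $P_1$. Since both are knots, the tangle $O$ outside the disc joins $x_1$ to $x_3$ and $x_2$ to $x_4$. Let $\xi$ be the sum of the maps $\zeta$ along the strand of $O$ from $x_1$ to $x_3$, so that $[d,\xi]=r$.

\begin{lemma}\label{band}
The map $\Phi=\xi\otimes\sigma+1\otimes\eta$ from $C(D_0)=C(O)\otimes P_0$ to $C(D_1)=C(O)\otimes P_1$ is a chain map of degree $0$, and it induces an isomorphism on homology.
\end{lemma}

\begin{proof}
We have $[d,\Phi]=r\sigma+r\sigma=0$. Choose inverse equivalences $\iota:P_\times\to C(O)$ and $\pi:C(O)\to P_\times$. The complex $\End(P_\times)$ vanishes in degrees below $-2$, and its homology lies in even degrees. Hence $\pi\iota=1$, and $r$ has only one null-homotopy of degree $-1$. So $\pi\xi\iota$ is the map $\xi_0$ given on $Q_\times$ by $1\mapsto\theta$, $\theta\mapsto0$.

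It therefore suffices to consider $\xi_0\otimes\sigma+1\otimes\eta$ from $P_\times\otimes P_0$ to $P_\times\otimes P_1$. This is the tensor product of the identity on $K(y,x_4)\otimes K(y,x_4)$, which has homology $A$, with a map $Q_\times\otimes Q_0\to Q_\times\otimes Q_1$. By Lemma \ref{structure} the last two complexes have one-dimensional homology. The map between them sends the cycle
\[ 1\otimes1+q\,\theta\otimes\theta\qquad\text{to}\qquad1\otimes1+p\,\theta\otimes\theta. \]
The image is not a boundary, because no entry of the differential has a constant term.
\end{proof}

We now attach surfaces to maps.

\begin{definition}\label{cost}
Let $T$ and $T'$ be crossingless marked diagrams in a disc $B$ with the same set $X$ of endpoints. A \emph{term} from $T$ to $T'$ consists of
\begin{itemize}
\item a compact surface $Z$, properly embedded in $B\times[0,1]$ and bounded by $T\times\{0\}$, $T'\times\{1\}$ and $X\times[0,1]$;
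\item for each component $Z_i$, a homogeneous map $\phi_i:C(T\cap Z_i)\to C(T'\cap Z_i)$, linear over the set $X_i$ of endpoints on $Z_i$.
\end{itemize}
The $\phi_i$ need not commute with $d$. The term represents the map $\bigotimes_i\phi_i$. The \emph{excess} of $\phi_i$ is
\[ \epsilon_i=\tfrac12|X_i|-\chi(Z_i)-\deg\phi_i, \]
and the \emph{cost} of the term is $\sum_i\max(0,\epsilon_i)$. A map has \emph{cost at most $c$} if it is a sum of maps represented by terms of cost at most $c$. For $c<0$ this means that it is zero.
\end{definition}

We use the same language with $\overline C$ in place of $C$. Terms can be stacked or placed side by side. The quantity $\frac12|X|-\chi$ is additive under both operations, so the excess on a component of the result is the sum of the excesses of its parts. In particular cost is subadditive. An identity map, carried by a product surface, has all excesses zero. The maps $\sigma$ and $\eta$, carried by a saddle, have costs $0$ and $1$.

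\begin{lemma}\label{primitive}
In the complex $\Hom(C(T),C(T'))$:
\begin{enumerate}
\item every homology class has a representative of cost $0$;
\item every boundary of cost at most $c$ is the boundary of a map of cost at most $c+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{structure}(1) to each component of $T$, obtaining maps $\iota_i$, $\pi_i$ and homotopies $g_i$ with $1+\iota_i\pi_i=[d,g_i]$. Their tensor products give $\iota:\overline C(T)\to C(T)$ and $\pi:C(T)\to\overline C(T)$, with $1+\iota\pi=[d,g]$ for
\[ g=\sum_i\iota_1\pi_1\otimes\dots\otimes\iota_{i-1}\pi_{i-1}\otimes g_i\otimes1\otimes\dots\otimes1. \]
Using product surfaces, $\iota$ and $\pi$ have cost $0$ and $g$ has cost at most $3$. Define $\iota',\pi',g'$ for $T'$ in the same way.

The reduced factorizations have finite rank, so
\[ \Hom(\overline C(T),\overline C(T'))=\bigotimes_\Gamma\HH_\Gamma, \]
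with one factor for each closed curve $\Gamma$ formed by $T$ and $T'$ on the sphere $\partial(B\times[0,1])$. If $\Gamma$ contains $2m$ endpoints, then $\HH_\Gamma$ has homology in degrees $m-1$ and $m+1$. A representing cycle, carried by a disc bounded by $\Gamma$, thus has excess $0$ or $-2$. These discs can be chosen disjoint, which proves (1).

For (2), choose on each $\HH_\Gamma$ a projection of degree $0$ onto a space of cycles representing homology, together with a homotopy of degree $-3$ to the identity. The formula used for $g$ combines these into an operator $G$ with $\bar z=[d,G\bar z]$ for every boundary $\bar z$. Each summand of $G$ is a tensor product of operators on the $\HH_\Gamma$, one of degree $-3$ and the others of degree $0$. Each $\Gamma$ lies on a single component of the surface of a term. So a summand of $G$ takes a term to a term with the same surface, in which one excess has gone up by $3$ and the others are unchanged.

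If $z$ is a boundary, then so is $\pi'z\iota$, and
\[ z=[d,\ \iota'G(\pi'z\iota)\pi+g'z+\iota'\pi'zg\,]. \]
Each of the three summands raises the cost of $z$ by at most $3$.
\end{proof}

\begin{definition}
Let $D$ and $D'$ be marked diagrams in a disc with the same endpoints. A map $C(D)\to C(D')$ has \emph{weight at most $\lambda$} if, for all states $v$ and $v'$, its component $C(D_v)\to C(D'_{v'})$ has cost at most
\[ \lambda+3(\kappa(v')-\kappa(v)). \]
Costs of components are computed without the shifts $\{2\kappa\}$.
\end{definition}

\begin{lemma}\label{zeta}
Each map $\zeta$ has weight at most $3$.
\end{lemma}

\begin{proof}
On an arc, $\zeta$ has cost $1$. On a crossing, the component $P_1\to P_0$ has unshifted degree $1$. Carried by a saddle it has cost $0$, which is the bound required. The component $P_0\to P_1$ has unshifted degree $-3$, so its cost is at most $4$, and $6$ is allowed. A diagonal component is an element of degree $-1$ in $\End(K)\otimes\End(K)$. Since $\End(K)$ vanishes below degree $-1$, it is a sum of products of factors of degrees $-1$ and $0$, and has cost at most $1$.
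\end{proof}

The next lemma is where we use that $F$ is embedded.

\begin{lemma}\label{moves}
Let $D$ and $D'$ be the two sides of a Reidemeister move, or two markings of the same arc or crossing. Let $w=\pm1$ be the change in writhe for a first Reidemeister move, and let $w=0$ otherwise. There is a homotopy equivalence $C(D)\to C(D')$ of degree $0$ and weight at most $3w/2$.
\end{lemma}

\begin{proof}
Write $\HH=\Hom(C(D),C(D'))=\bigoplus_j\HH^j$, where $\HH^j$ consists of the components with $\kappa(v')-\kappa(v)=j$. This is a bounded double complex, with differentials $\partial_0=[d_0,\cdot\,]$ and $\partial_1=[d_1,\cdot\,]$.

Let $L$ be the closed planar diagram obtained by joining $D'$ to the reflection of $D$ in a line. It is a diagram of an unlink, and its writhe is $w$. Reflection exchanges the two resolutions of a crossing. So the pairs $(v,v')$ are the states of $L$, and the state $(v,v')$ has Khovanov homological degree $j+w/2$. By Lemma \ref{structure}, the page $E_1=H(\HH,\partial_0)$ is the Khovanov complex of $L$. Therefore $E_2$ is concentrated in $j_0=-w/2$, and $E_2\cong H(\HH)$ as graded vector spaces.

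By Lemma \ref{structure} again, $H(\HH)$ is one-dimensional in degree $0$, and its nonzero element is the class of a homotopy equivalence. Using Lemma \ref{primitive}(1), represent the corresponding element of $E_2$ by a $\partial_0$-cycle $f_{j_0}\in\HH^{j_0}$ whose components have cost $0$.

We construct $f_j\in\HH^j$ for $j>j_0$, of degree $0$ and cost at most $3(j-j_0)$, with $\partial_0f_j=\partial_1f_{j-1}$. Suppose $f_j$ has been found. Then $\partial_1f_j$ is a $\partial_0$-cycle, and its class in $E_1^{j+1}$ is a $\partial_1$-cycle. If $j=j_0$, this class is zero. If $j>j_0$, it is a $\partial_1$-boundary since $E_2^{j+1}=0$, so we can make it zero by adding to $f_j$ a $\partial_0$-cycle of cost $0$. The operator $\partial_1$ composes with maps $\sigma$ and does not increase cost. Lemma \ref{primitive}(2) now provides $f_{j+1}$.

The sum $f=\sum_jf_j$ is a cycle of degree $0$ whose leading part is nonzero in $E_2=E_\infty$. So $f$ is a homotopy equivalence. Its weight is at most $-3j_0=3w/2$.
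\end{proof}

Finally we put the surface in a standard position. For surfaces in $\mathbb R^4$ this is Kamada's normal form \cite{Ka}.

\begin{lemma}\label{movie}
Let $F\subset M\times I$ be connected and nonorientable, of genus $h$. After an isotopy of $F$, there is a Heegaard decomposition $M=V_0\cup(\Sigma\times[0,1])\cup V_1$ with the following properties. The part of $F$ over each handlebody $V_i$ projects injectively onto a union of meridian discs. The part over $\Sigma\times[0,1]$ is given by a movie of link diagrams on $\Sigma$. Apart from isotopies and Reidemeister moves, this movie consists, in order, of
\begin{enumerate}
\item births;
\item saddles which merge two components, ending with a knot;
\item $h$ saddles, each from a knot to a knot;
\item saddles which split a component in two;
\item deaths.
\end{enumerate}
The sum $W$ of the changes in writhe at the first Reidemeister moves is $\pm e(F)$.
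\end{lemma}

\begin{proof}
Take the spines of a Heegaard splitting to be transverse to the generic projection of $F$ and disjoint from its double points. Let $V_0$ and $V_1$ be thin neighbourhoods of the spines. What remains of $F$ is a link cobordism in $(\Sigma\times I)\times[0,1]$. By rearrangement of critical points in codimension two \cite{BP}, we may put the births first and the deaths last, with disjoint bands in between. These bands can be attached in any order, and sliding one over another is an isotopy.

We now have a handle decomposition of $F$, in which the meridian discs count as $0$-handles and $2$-handles. Attach first the bands of a spanning tree. Among the other bands choose a spanning tree of the dual decomposition, and attach those last. The remaining $h$ bands are attached to a disc and give a once-punctured copy of $F$. As in the classification of surfaces, they can be slid to form a boundary sum of $h$ M\"obius bands. A generic projection to $\Sigma$ then gives the movie \cite{CS2}.

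The unit vector field along $I$ defines a section of the normal bundle of $F$. It vanishes exactly at the branch points of the projection to $M$, which are the first Reidemeister moves. The index of each zero is the change in writhe, up to one overall sign convention \cite{CS1}. Hence $W=\pm e(F)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{euler} and \ref{main}]
Summing $F$ with a standard $\RP^2$ in a ball, of Euler number $\pm2$ with the appropriate sign, changes neither $[F]$ nor $h-|e|/2$. So we may assume that $F$ is nonorientable, and put it in the position of Lemma \ref{movie}. Reflecting $I$ changes every crossing and reverses the sign of $W$. So we may also assume that $W=-|e|$.

We assign a chain map to each step of the movie.
\begin{itemize}
\item To a meridian disc of $V_0$ or a birth, assign the inclusion of a cycle representing $1\in A$. To a meridian disc of $V_1$ or a death, assign a chain map of degree $-1$ inducing $x\mapsto1$ and $1\mapsto0$. Carried by the discs themselves, these have excess $0$.
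\item To a Reidemeister move or a change of marking, assign the map of Lemma \ref{moves}.
\item To a saddle of type (2) or (4), assign $\sigma$.
\item To a saddle of type (3), assign the map $\Phi$ of Lemma \ref{band}.
\end{itemize}
After the last saddle of type (3) we also multiply by the variable of one mark, which has cost $0$.

The composite is a map $\F\to\F$, and we claim that it is the identity. The homology of each frame is $A^{\otimes\ell}$, which is one-dimensional in its lowest and in its highest degree. Reidemeister moves and changes of marking give graded isomorphisms, so they preserve both of these classes. The discs of $V_0$ and the births produce the lowest class $1\otimes\dots\otimes1$. The merges preserve it by Lemma \ref{structure}(3), and the maps $\Phi$ preserve it by Lemma \ref{band}. Multiplication by the variable turns it into the highest class $x$. The splits take this to $x\otimes\dots\otimes x$, and the deaths and the discs of $V_1$ take that to $1$. This proves the claim.

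Now expand each $\Phi$ as a sum of products of local maps. Each summand is either $\eta$, of weight at most $1$, or one $\zeta$ followed by $\sigma$, of total weight at most $3$ by Lemma \ref{zeta}. The whole composite becomes a sum of products of local maps, and in each product the weights add up to at most
\[ 3h+\tfrac32W=3(h-|e|/2). \]
Expand further into components between states, and then into terms. Since the total is $1$, some product of terms is nonzero. Fix one. Its first and last frames are empty, so the changes in $\kappa$ add up to zero. The costs of its terms therefore add up to at most $3(h-|e|/2)$.

The surfaces of these terms lie in disjoint balls in $\Sigma\times[0,1]$. Outside the balls, let the chosen resolutions of the frames sweep out a surface as the movie runs. Together with the meridian discs, these pieces form a closed surface $S$ embedded in $M$. It agrees with the projection of $F$ outside the balls and thin tubes around the double curves. The union of the balls and tubes has the homotopy type of a graph, and so has no second homology. Hence $[S]=[F]$.

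Our product of terms is the tensor product, over the components $S_i$ of $S$, of homogeneous maps $\F\to\F$. Each of these is nonzero, so each has degree $0$. By additivity, the excesses of the factors lying on $S_i$ add up to $-\chi(S_i)$. Thus $\max(0,-\chi(S_i))$ is at most the sum of the positive excesses on $S_i$. Summing over $i$ gives
\[ \|[F]\|\leq\chi_-(S)\leq3(h-|e|/2).\qedhere \]
\end{proof}

\section{Generalizations to immersed surfaces}

Theorem \ref{euler} extends to surfaces which are neither connected nor embedded. For an immersed closed surface we keep the definition $h(F)=\dim H_1(F;\Z_2)$, and we let $e(F)$ be the Euler number of the normal bundle of the immersion.

\begin{corollary}
If $F$ is a closed surface immersed in $M\times I$, whose only singularities are $n$ transverse double points, then
\[ \|[F]\|\leq3\bigl(h(F)+n-|e(F)|/2\bigr). \]
\end{corollary}

\begin{proof}
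Joining the components by tubes changes none of $[F]$, $h$, $e$ and $n$, so we may assume that $F$ is connected. At a double point, orient the two sheets locally and replace them by the annulus compatible with these orientations. This preserves $[F]$, raises $h$ by $2$, and changes $e$ by twice the local intersection sign. Reversing one local orientation reverses that sign, so we can arrange that $|e|$ goes up by $2$. Removing each double point therefore raises $h-|e|/2$ by $1$, and Theorem \ref{euler} applies to the result.
\end{proof}

For example, the class $a$ of Proposition \ref{example} is represented by generic immersions of a surface of genus $3$ in $M_k\times I$, and every such immersion has at least $(k-11)/3$ double points.

\end{document}
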